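\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Wc}{\mathcal W}
\newcommand{\ag}{\mathfrak a}
\newcommand{\g}{\mathfrak g}
\newcommand{\Gg}{\mathfrak G}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
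\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Convergent noncommutative deformations]{Convergent noncommutative deformations and Mukai duality for smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth and proper DG category over $\C$ has a convergent Kuranishi family. This is a holomorphic family of curved differential graded algebras which realizes all the deformations controlled by Hochschild cohomology, and which has a proper category of modules at each point of its base. We then prove that every Fourier--Mukai equivalence extends to these families. In particular, every holomorphic Poisson structure on a projective manifold integrates to a non-formal deformation. Along deformations of the complex structure and of the trivial gerbe, algebraic or not, the fibers are the usual derived categories of twisted coherent sheaves.
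\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper has two aims. One is to construct the noncommutative deformations of an arbitrary smooth projective variety at actual complex values of the parameters. The other is to extend Fourier--Mukai equivalences to them.

Let us recall the problem. The first order deformations of the derived category $D^b(X)$ of a projective manifold form the space $HH^2(X)$, which has three summands:
\begin{enumerate}
\item $H^1(X;T_X)$, which moves the complex structure;
\item $H^2(X;\Oc_X)$, which turns on a gerbe;
\item $H^0(X;\wedge^2T_X)$, which makes $X$ noncommutative.
\end{enumerate}
An equivalence $D^b(X)\simeq D^b(Y)$ may mix the summands. Toda showed that it extends to the corresponding first order deformations \cite{Toda1}. Extensions to formal deformations were obtained in \cite{BBP} for tori and in \cite{ABP} in greater generality.

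Block \cite{B1,B2} set out to replace the formal parameter by a number. He encoded a space in a curved DGA, attached to it a perfect category $\Pc$ and a quasi-perfect category $q\Pc$, and formulated Mukai duality between a noncommutative complex torus and a gerbe on the dual torus. Antweiler and Block \cite{AB} have completed that theorem for the perfect categories and extended it to generalized complex tori; see also \cite{ACHRW}. These results rest on the explicit product of the noncommutative torus. As is pointed out in \cite{AB}, it has not been known whether a general holomorphic Poisson structure gives a non-formal deformation at all, even as an $A_\infty$-algebra.

The difficulty is curvature. If a generator of $D^b(X)$ deforms along with the category, one can try to algebraize its endomorphism algebra, as in Kontsevich's semi-formal quantization \cite{K2}. In a general direction no generator deforms. Already for a K3 surface most of the deformations are transcendental, so an analytic construction is needed. (For K3 surfaces there is a construction of a different kind, using moduli spaces of sheaves, in \cite{MM}.)

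Let $\Cc$ be any smooth and proper DG category over $\C$, triangulated and idempotent complete. We construct a germ of a complex space $(S,0)$ with tangent space $HH^2(\Cc)$, and a holomorphic family of curved DGAs over $S$, with perfect categories $\Pc_s$. The results are these.
\begin{enumerate}
\item The completion of the family at $0$ is the miniversal formal deformation of $\Cc$ (Theorem \ref{kuranishi}).
\item Every equivalence $\Cc\simeq\Cc'$ extends to an isomorphism $g:S\to S'$ and a holomorphic family of kernels giving equivalences $\Pc_s\simeq\Pc'_{g(s)}$ and $q\Pc_s\simeq q\Pc'_{g(s)}$ (Theorem \ref{duality}). In particular the germ of the family depends only on $\Cc$.
\item Each $\Pc_s$ is proper, and $\Pc_0\simeq\Cc$. The nearby fibers of any smooth and proper family through $\Cc$ occur among the $\Pc_s$. Objects have convergent versal deformations (Corollary \ref{properties}).
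\item For $\Cc=D^b(X)$, every holomorphic Poisson structure integrates to an arc in $S$ (Corollary \ref{poisson}). The twisted derived categories of the small deformations of $X$, projective or not, occur among the $\Pc_s$ (Theorem \ref{dolbeault}).
\end{enumerate}

These results are local in the parameter, and the central fiber must be smooth and proper. The algebra that we deform is Morita equivalent to the Dolbeault algebra of $X$, and is not that algebra itself. We do not prove that Kontsevich's quantization series converges, only that it can be matched to any order by a convergent one.

Our curved DGAs are algebras of convergent power series in finitely many noncommuting variables, with the differential as the unknown. Convergent models of a single variety appear in work of Fukaya \cite{F}, Tu \cite{Tu} and Toda \cite{Toda2}. A change of differential is an unbounded perturbation, because a derivation acts on every letter of a word. The main observation is that smoothness of $\Cc$ supplies a parametrix which acts only at the \emph{ends} of a word. Its commutator with any derivation is then bounded. This is enough to carry out Kuranishi's construction \cite{Ku} by a Newton iteration of Kolmogorov--Moser type, and it makes Morita equivalences stable under deformation. Operators acting at the ends of words appear in an algebraic context in Chen and Wang's work on singularity categories \cite{CW}.

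\section{The quasi-perfect category of a convergent curved DGA}

Tensor products are completed projective tensor products. A grading on a Fr\'echet space is a continuous circle action, and complexes of morphisms are formed from continuous homogeneous maps. We use the Koszul sign rule. An equivalence of DG categories means a quasi-equivalence.

\subsection{Convergent curved DGAs}

Let $x_1,\dots,x_n$ be noncommuting variables of given integer degrees. The \emph{order} of a formal series $f=\sum f_ww$ is the length of the shortest word occurring in it. Put $\|f\|_r=\sum|f_w|r^{|w|}$, let $\Lambda_r$ be the Banach algebra of series with $\|f\|_r<\infty$, and set
\[
\Lambda=\bigcup_{r>0}\Lambda_r,\qquad \Lambda(r)=\bigcap_{r'<r}\Lambda_{r'} .
\]
Thus $\Lambda(r)$ is a Fr\'echet algebra. For a derivation $\delta$ put $|\delta|_r=\max_i\|\delta x_i\|_r$. We have the Cauchy estimate
\begin{equation}\label{cauchy}
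\|\delta f\|_{r'}\le \frac{|\delta|_{r'}\|f\|_r}{r-r'},\qquad r'<r .
\end{equation}

Let $(T,0)$ be a germ of a complex space, possibly singular or nonreduced. Its local ring $\Oc_T$ is the union of the Banach algebras $\Oc_{T,\epsilon}$, the images of the algebras of absolutely convergent series on polydiscs of radius $\epsilon$. A series is \emph{convergent over $T$} if it lies in some $\Oc_{T,\epsilon}\otimes\Lambda_r$. If it vanishes at $0\in T$, its norm tends to zero with $\epsilon$. The same terms apply to tensor products of several such algebras.

\begin{defn}
A \emph{convergent curved DGA} over $T$ is a triple $(\Lambda,d,c)$, where $d$ is a derivation of degree one, $c$ has degree two, the series $dx_i$ and $c$ are convergent over $T$, and
\[
d^2=[c,\cdot\,],\qquad dc=0 .
\]
It is \emph{pointed} if the series $dx_i$ have no constant term.

A \emph{finite bimodule} over $(\Lambda,d,c)$ and $(\Lambda',d',c')$ is a free bimodule $\Uc=\Lambda\otimes U\otimes\Lambda'$, with $U$ graded and finite dimensional, together with a connection $\mathbb U$ of degree one which is convergent over $T$ and satisfies $\mathbb U^2u=cu-uc'$. Taking one of the algebras to be $\C$ defines finite left and right modules.
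\end{defn}

Dropping convergence in the $x_i$ gives the \emph{formal} versions of these notions. The next definition is modelled on \cite{B2}.

\begin{defn}
For $t\in T$ near $0$ and $r$ small, an object of the \emph{quasi-perfect category} $q\Pc_t(r)$ is a module $E=N\otimes\Lambda(r)$, with $N$ a graded Fr\'echet space, together with a continuous $d_t$-connection $\mathbb E$ such that $\mathbb E^2e=-ec_t$. Morphisms are continuous module maps, with the usual differential. The \emph{perfect category} $\Pc_t(r)$ consists of the homotopy retracts of the objects with $\dim N<\infty$.
\end{defn}

The homotopy category of $q\Pc_t(r)$ is triangulated and has countable products. So idempotents split in it \cite{BN}, and also in that of $\Pc_t(r)$.

The kernel $\Omega$ of the product $\Lambda\otimes\Lambda\to\Lambda$ is the free bimodule on the elements $x_i\otimes1-1\otimes x_i$. This holds for $\Lambda(r)$ too, by the estimate used in \eqref{cauchy}. With $\sigma$ a symbol of degree $-1$, the \emph{diagonal} is the finite bimodule $\Dc=(\Lambda\otimes\Lambda)\oplus\sigma\Omega$ with
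\[
\mathbb D(1\otimes1)=\sigma(c\otimes1-1\otimes c),\qquad \mathbb D(\sigma\omega)=\omega-\sigma\, d\omega .
\]

\begin{lem}\label{unit}
For every $E$ in $q\Pc_t(r)$ the product $E\otimes_{\Lambda(r)}\Dc\to E$ is a homotopy equivalence.
\end{lem}
\begin{proof}
It splits as a map of graded modules, since $E$ is free. Its kernel $E\otimes_{\Lambda(r)}(\Omega\oplus\sigma\Omega)$ is contracted by $\omega\mapsto\sigma\omega$.
\end{proof}

If $\Lambda$ is pointed we may set the right hand variables of $\Dc$ equal to zero. This gives a finite left module $\Kc=\Lambda\oplus\sigma\Lambda_+$, where $\Lambda_+$ consists of the series without constant term, and
\[
\mathbb K(f+\sigma g)=df+g+\sigma(fc-dg).
\]
The operator $h(f+\sigma g)=\sigma(f-f(0))$ satisfies
\begin{equation}\label{koszul}
(1-[\mathbb K,h])(f+\sigma g)=f(0).
\end{equation}
In the basis $1,\sigma x_1,\dots,\sigma x_n$, it deletes the last letter of a word. Its commutator with left multiplication by $a$ sends $f+\sigma g$ to $\pm f(0)\,\sigma(a-a(0))$, and so also factors through the constant term. Symmetrically there is a right module $\Kc^\circ$. A bimodule is \emph{cellular} if it is obtained from $\Kc\otimes\Kc^\circ$ by finitely many shifts and cones.

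\subsection{Review of Koszul duality}

For the facts in this subsection see \cite{LH,KS,P}. Adjoin to $\Lambda$ a variable $e$ of degree one, and put
\[
Q(f)=df+[e,f],\qquad Q(e)=e^2-c .
\]
The curved DGA axioms say that $Q^2=0$. So a formal curved DGA is the same thing as a strictly unital curved $A_\infty$-algebra $A$, finite and free over $\Oc_T$, whose unit is dual to $e$. It is pointed exactly when $A$ is uncurved.

The derivations which send $e,x_1,\dots,x_n$ into $\Lambda$ form a DG Lie algebra $\g\cong\Lambda^{n+1}$ with differential $[Q,\cdot\,]$. Its Maurer--Cartan elements are the changes of $(d,c)$. Its formal version is the normalized Hochschild DG Lie algebra of $A$. As a complex, $\g[-1]=\Hom(\Dc,\Lambda)$.

Let $\Lambda,\Lambda'$ be pointed, with $A_\infty$-algebras $A,A'$. Dualizing the reduced bar construction gives a contravariant identification of finite formal bimodules with strictly unital $A_\infty$-bimodules which are finite and free over $\Oc_T$. Homotopy classes of maps become morphisms in the derived category, and tensor products become derived tensor products. The bimodule $\Dc$ corresponds to $A$, and $\Kc\otimes\Kc^\circ$ to the free bimodule $A\otimes A'$.

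We call $\Lambda$ \emph{smooth} if it is pointed and $A$ is a perfect bimodule over itself, relative to $\Oc_T$. If $\Lambda$ and $\Lambda'$ are smooth, every bimodule which is perfect over $\Oc_T$ is perfect \cite{TV}. Hence:
\begin{equation}\label{retract}
\text{every finite formal bimodule is a homotopy retract of a cellular one.}
\end{equation}
If moreover $T$ is a point, every perfect bimodule comes from a finite formal one, and every equivalence $\Perf A\simeq\Perf A'$ is given by an invertible bimodule \cite{Toen}.

\subsection{End operators}

A \emph{word space} is a finite direct sum of spaces $U\otimes\Lambda^1\otimes\cdots\otimes\Lambda^k$, where $k\ge0$, $U$ is finite dimensional, and each $\Lambda^j$ is a copy of one of the algebras under consideration. A choice of radius for each algebra gives a norm on every word space. A choice $\delta$ of a derivation for each algebra acts on every word space by the Leibniz rule.

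\begin{defn}
An \emph{end operator} is a finite sum of composites of the following maps between word spaces:
\begin{enumerate}
\item linear maps of the spaces $U$;
\item multiplication of the $k$ factors, on the left and on the right, by a convergent series in $2k$ factors;
\item the map which deletes the first (or last) letter of one factor if that letter is $x_i$, and is zero otherwise;
\item taking the constant term in one factor, or inserting a new factor $1$.
\end{enumerate}
\end{defn}

An end operator extends to formal series, and lowers order by a bounded amount.

\begin{lem}\label{commutator}
Let $H$ be an end operator. There is $r_0>0$ such that, uniformly for radii in a compact subset of $(0,r_0)$,
\[
\|H\|\le C,\qquad \|[\delta,H]\|\le C|\delta|
\]
for all homogeneous derivations $\delta$. If $\delta$ is convergent, $[\delta,H]$ is an end operator.
\end{lem}
\begin{proof}
It suffices to treat the generators. Type (1) and insertion commute with $\delta$. The commutator with multiplication by $\phi$ is multiplication by $\delta\phi$, and \eqref{cauchy} applies. Let $\iota_i$ delete a first letter $x_i$, let $\pi$ be the constant term, and let $L_a$ be left multiplication by $a$. Applying $\delta$ to $f=\pi f+\sum_jx_j\iota_jf$ gives
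\[
[\iota_i,\delta]=\sum_j\iota_iL_{\delta x_j}\iota_j,\qquad \pi\delta=\sum_j\pi L_{\delta x_j}\iota_j .
\]
Since $\|\iota_j\|\le1/r$, the estimate follows. Last letters are treated in the same way.
\end{proof}

\begin{prop}\label{gaga}
Let $\Lambda,\Lambda'$ be smooth and convergent over $T$.
\begin{enumerate}
\item Passing to formal series induces quasi-isomorphisms on the complexes of morphisms between finite bimodules. Every finite bimodule is a homotopy retract, by convergent maps, of a convergent cellular one.
\item If $T$ is a point, every finite formal bimodule is homotopy equivalent to a convergent one.
\end{enumerate}
\end{prop}
\begin{proof}
The complex $\Hom(\Uc,\Kc\otimes\Kc^\circ)$ is a word space with two factors. Let $\partial$ be its differential, and let $h_1,h_2$ be the operators $h$ on the two factors. By \eqref{koszul} and the remark after it, $p_i=1-[\partial,h_i]$ factors through the constant term of the $i$th factor. It does not lower order in the other factor. So the identity is homotopic to $p_1p_2$, which factors through the constant term and takes formal series to convergent ones. The quotient of the formal complex by the convergent one is therefore acyclic. By induction the same holds for $\Hom(\Uc,\Fc)$ with $\Fc$ convergent and cellular. In particular every formal cellular bimodule is equivalent to a convergent one.

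By \eqref{retract}, $\Uc$ is formally the image of a homotopy idempotent $a$ of a cellular bimodule, and $\Cone(1-a)\simeq\Uc\oplus\Uc[1]$. So there is a convergent closed map $\Uc\oplus\Uc[1]\to\Fc$, with $\Fc$ cellular, which is a formal equivalence. Its cone, with connection $\mathbb X$, is acyclic at $t=0$, $x=0$. Choose a constant contraction $h_0$ there. Then $[\mathbb X,h_0]$ is a closed endomorphism equal to $1$ at the origin, so it has a convergent inverse, and the cone is contractible. This proves (1).

For (2), let $\Uc$ be formal, and choose a convergent $\Fc\simeq\Uc\oplus\Uc[1]$ as before. Cancel invertible matrix entries until the connection of $\Fc$ has no constant term. Homotopic endomorphisms of $\Fc$ then have the same constant term. By (1), the projection onto $\Uc$ is represented by a convergent closed endomorphism $a$, and $a^2-a$ has no constant term. Hence
\[
\tfrac12+(a-\tfrac12)\bigl(1+4(a^2-a)\bigr)^{-1/2}
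\]
is a convergent closed idempotent. It is conjugate to its constant term $a(0)$, so its image is a finite bimodule. The map from this image to $\Uc$ is a quasi-isomorphism on constant terms, hence a formal equivalence.
\end{proof}

\begin{prop}\label{parametrix}
Work over a point, with smooth convergent algebras. The tensor product $\Uc\otimes_{\Lambda'}\Wc$ of two finite bimodules is homotopy equivalent to a finite bimodule, by end operators which are bimodule maps. The complex $\g$, and the complex of morphisms from a finite bimodule to a finite bimodule or to such a product, are homotopy equivalent by end operators to finite dimensional complexes.
\end{prop}
\begin{proof}
On $\Kc^\circ\otimes_\Lambda\Kc$ the operator $1-[\partial,h]$ factors through the constant term. Its image is a finite dimensional subcomplex, of which $\Kc^\circ\otimes_\Lambda\Kc$ is a homotopy retract. So $\Kc^\circ\otimes_\Lambda\Kc$ is equivalent by end operators to a finite dimensional complex. This proves the first assertion when both bimodules have the form $\Kc\otimes\Kc^\circ$. Morphisms of $\Uc$ or $\Wc$ induce end operators on the product, so the assertion is preserved by cones in each variable. It is preserved by retracts, since homotopy idempotents of finite bimodules split by Proposition \ref{gaga}. Part (1) of that proposition gives the general case.

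The dual $\Uc^\vee=\Hom(\Uc,\Lambda\otimes\Lambda')$ is a finite $\Lambda'$-$\Lambda$-bimodule, and $\Hom(\Uc,\Wc)$ is the product of $\Uc^\vee$ and $\Wc$ over both algebras. Thus each complex in the second assertion is a cyclic tensor product of finite bimodules; for $\g$ the only factor is $\Dc^\vee$. The same reduction leads to a tensor product of copies of $\Kc^\circ\otimes_\Lambda\Kc$.
\end{proof}

\begin{prop}\label{algebraic}
If $\Lambda$ is smooth and convergent over $T$, then $\Pc_t(r)\simeq\Perf(A_t^{\op})$ for all small $r$ and $t$.
\end{prop}
\begin{proof}
By Proposition \ref{gaga}, $\Dc$ is a retract of a cellular bimodule, for a fixed radius and on a fixed neighborhood of $0$. By Lemma \ref{unit}, a finite module $E$ over $\Lambda(r)$ is then a retract of an iterated cone of shifts of $(E\otimes_{\Lambda(r)}\Kc)\otimes\Kc^\circ$. The operator $h$ shows that $E\otimes_{\Lambda(r)}\Kc$ is equivalent to a finite dimensional complex. So $\Kc^\circ$ generates $\Pc_t(r)$. As in the proof of Proposition \ref{gaga}, $\End(\Kc^\circ)$ is quasi-isomorphic to its formal version, and that is quasi-isomorphic to $A_t^{\op}$.
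\end{proof}

\subsection{DG-equivalences and finiteness}

From now on only the central fibers are assumed to be smooth. The other fibers need not be pointed.

\begin{lem}\label{stable}
Let $\partial_0$ be a differential on a word space, and let $H$ be an end operator with $[\partial_0,H]=1-p$, where $p$ is a projection of finite rank. Fix small radii, and complete the word space using the algebras $\Lambda(r)$. Let $\partial=\partial_0+\delta+\beta$ be another differential, where $\delta$ is a derivation, $\beta$ is bounded, and $|\delta|$ and $\|\beta\|$ are small enough for all radii in $[r/2,r)$.

Then the complex is the direct sum of a contractible complex and a complex with the same graded dimension as the image of $p$. If $\partial_0$ and $\partial$ are instead connections on a bimodule, $H$ is a bimodule map and $p=0$, then the bimodule is contractible for $\partial$.
\end{lem}
\begin{proof}
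The operator $\Theta=[\partial,H]$ commutes with $\partial$. By Lemma \ref{commutator} it is close to $1-p$ in each of the norms. Its Riesz projection for the part of the spectrum near $0$ is a chain map close to $p$. On the kernel of that projection $\Theta$ is invertible and null-homotopic.
\end{proof}

A map of modules has \emph{finite rank} if it factors through a finitely generated free graded module. Such maps form an ideal which is stable under the differential. The following is a curved form of a criterion of Quillen \cite{Q}; compare \cite{B1,AB}.

\begin{lem}\label{quillen}
Let $E$ be in $q\Pc_t(r)$. Suppose that $[\mathbb E,H]$ differs from an invertible module map $\Theta$ by a map of finite rank, for some module map $H$. Then $E$ lies in $\Pc_t(r)$.
\end{lem}
\begin{proof}
The map $[\mathbb E,\Theta]$ has finite rank. So with $k=\Theta^{-1}H$ we have $1-[\mathbb E,k]=ab$, where $b:E\to L$ and $a:L\to E$ have degree zero and $L$ is free on finitely many generators $l_i$. Adjoin generators $l_i'$, and put
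\[
\mathbb Ll_i=l_i',\qquad \mathbb Ll_i'=-l_ic,\qquad a(l_i')=\mathbb Ea(l_i).
\]
Now $L$ is a finite module and $a$ is closed. The map $\gamma=\mathbb Lb-b\mathbb E$ is closed and $a\gamma=0$. Hence $\mathbb L'=\mathbb L-\gamma a$ has the same square as $\mathbb L$, and $a$ is closed for it. For $b'=b+\gamma k$ we find
\[
\mathbb L'b'-b'\mathbb E=\gamma(1-ab)-\gamma[\mathbb E,k]=0 .
\]
Since $ab'=ab$ is homotopic to $1$, the module $E$ is a retract of $(L,\mathbb L')$.
\end{proof}

\begin{prop}\label{finite}
Let $\Uc$ be a finite bimodule over $T$. For small $r,r'$ there is a neighborhood of $0$ on which the functor
\[
\Uc_{t*}:q\Pc_t(r)\to q\Pc'_t(r'),\qquad E\mapsto E\otimes_{\Lambda(r)}\Uc_t
\]
takes $\Pc_t(r)$ into $\Pc'_t(r')$.
\end{prop}
\begin{proof}
Here finite rank refers to the right $\Lambda'$-module structure. At $t=0$, consider the right linear end operators which commute with left multiplications up to finite rank. Taken modulo finite rank, they are the morphisms of a DG category whose objects are the finite bimodules. In this category $\Kc\otimes\Kc^\circ$ is contractible, by \eqref{koszul}. So is $\Uc_0$, by Proposition \ref{gaga}. Let $H$ be a contraction.

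If $E$ is finite, the connection of $\Uc_{t*}E$ is $1\otimes\mathbb U_t$ plus a matrix of left multiplications. Its commutator with $H$ is therefore
\[
1+[\mathbb U_t-\mathbb U_0,H]+(\text{finite rank}).
\]
The second term does not depend on $E$, and is small by Lemma \ref{commutator}. Apply Lemma \ref{quillen}.
\end{proof}

\section{Mukai duality for noncommutative deformations}

\subsection{Solving the Maurer--Cartan equation}

Let $\Gg_\tau$, for $\frac14\le\tau\le1$, be graded Banach spaces with norm decreasing inclusions $\Gg_\tau\subset\Gg_{\tau'}$ for $\tau'<\tau$. Suppose we have a Lie bracket and a derivation $\partial$ of degree one, both continuous from the index $\tau$ to every smaller index. Let $F\in\Gg_1$ have degree two and satisfy $\partial^2=\ad F$ and $\partial F=0$.

\begin{lem}\label{newton}
Suppose that $H$ has degree $-1$, that $M\ge1$, and that for all $\tau'<\tau$
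\begin{gather*}
\|H\|_\tau\le M,\qquad \|[\partial,H]-1\|_\tau\le\tfrac14,\\
\|[a,b]\|_{\tau'}\le\frac{L\|a\|_\tau\|b\|_\tau}{\tau-\tau'},\qquad
\|[\ad a,H]\|_{\tau'}\le\frac{L\|a\|_\tau}{\tau-\tau'} .
\end{gather*}
If $LM^2\|F\|_1\le2^{-7}$, there is $Y\in\Gg_{1/2}$ of degree one with $F+\partial Y+\frac12[Y,Y]=0$.
\end{lem}
\begin{proof}
Put $\tau_j=\frac12+2^{-j-1}$ and $Y_0=0$. Given $Y_j$, set
\begin{gather*}
\partial_j=\partial+\ad Y_j,\qquad F_j=F+\partial Y_j+\tfrac12[Y_j,Y_j],\qquad \Theta_j=[\partial_j,H],\\
z_j=-H\Theta_j^{-1}F_j,\qquad Y_{j+1}=Y_j+z_j .
\end{gather*}
We have $\partial_jF_j=0$ and $[\partial_j,\Theta_j]=[\ad F_j,H]$. It follows that
\begin{equation}\label{error}
F_{j+1}=-H\Theta_j^{-1}[\ad F_j,H]\,\Theta_j^{-1}F_j+\tfrac12[z_j,z_j].
\end{equation}
Let $\eta_j=LM^2\|F_j\|_{\tau_j}$. As long as $\|\Theta_j-1\|_\tau\le\frac12$ for $\tau\le\tau_j$, equation \eqref{error} gives $\eta_{j+1}\le2^{j+5}\eta_j^2$, and so $\eta_j\le2^{-7}4^{-j}$. In turn, for $\tau\le\tau_{j+1}$,
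\[
\|\Theta_{j+1}-1\|_\tau\le\tfrac14+\sum_{i\le j}2^{i+3}\eta_i\le\tfrac38 .
\]
So the induction continues, and $Y=\sum z_j$ converges in $\Gg_{1/2}$ to a solution.
\end{proof}

The proof needs the bound on $[\partial,H]-1$ only on a closed subspace which contains the $F_j$ and is preserved by the $\partial_j$ and $\Theta_j$.

\begin{prop}\label{model}
Every smooth and proper DG algebra over $\Oc_T$, with nonzero central fiber, is quasi-isomorphic to the $A_\infty$-algebra of a smooth convergent curved DGA over $T$.
\end{prop}
\begin{proof}
Homotopy transfer to a minimal complex of free $\Oc_T$-modules gives a smooth formal structure $Q$. Consider the formal complex $\g$, with $\partial=[Q,\cdot\,]$, and end operators made from formal series. Those which kill all series of high order form an ideal. By \eqref{koszul}, \eqref{retract} and the reduction in Proposition \ref{parametrix}, the identity of $\g$ is null-homotopic modulo this ideal. So there are $m\ge1$ and a formal end operator $\widehat H$, lowering order by at most $m$, with $[\partial,\widehat H]=1$ in orders $\ge m$.

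First we show that a structure $Q+y$ is isomorphic to $Q$ if $y$ has order $k\ge2m+2$. Since $\partial y=-\frac12[y,y]$, the difference $y-\partial\widehat Hy=\widehat H\partial y$ has order $>k$. The gauge transformation $\exp(\widehat Hy)$ replaces $y$ by this difference plus terms of order at least $2(k-m)-1>k$. Repeating the step gives a formal isomorphism.

Now truncate the series occurring in $\widehat H$, so as to obtain a polynomial end operator $H$ for which $\widehat H-H$ raises order. Put $\ell=3m+2$, and let $Q'$ be the part of $Q$ of length less than $\ell$. Then $F=\frac12[Q',Q']$ is a polynomial of order $\ge\ell$. The operator $[\ad Q',H]-1$ is a polynomial end operator, and it raises order on the subspace $\g_{\ge\ell}$ of elements of order $\ge\ell$.

Use the norms $\|\cdot\|_{\tau r}$, over one Banach algebra $\Oc_{T,\epsilon}$ containing the finitely many coefficients involved. A polynomial end operator is a finite sum of terms homogeneous for word length, and a term which changes length by $j$ has norm $O(r^j)$. So as $r\to0$ we have $[\ad Q',H]-1=O(r)$ on $\g_{\ge\ell}$. By \eqref{cauchy}, Lemma \ref{commutator} and rescaling of the variables,
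\[
M=O(r^{-m}),\qquad L=O(r^{-m-1}),\qquad \|F\|=O(r^\ell).
\]
Thus $LM^2\|F\|=O(r)$. In the iteration each $z_j$ has order $\ge\ell-m$. So $\partial_j$ and $\Theta_j$ preserve $\g_{\ge\ell}$, and $F_{j+1}\in\g_{\ge\ell}$ by \eqref{error}. Lemma \ref{newton} gives a convergent structure $Q'+Y$. It differs from $Q$ in orders $\ge\ell-m=2m+2$, so it is isomorphic to $Q$.
\end{proof}

\subsection{The Kuranishi family}

We shall need one construction for algebras, kernels and objects. By a \emph{deformation problem} over $T$ we mean a word space $\ag$ with a Lie bracket, together with a derivation $\partial$ of degree one and an element $F$ of degree two, both convergent over $T$, such that $\partial^2=\ad F$, $\partial F=0$ and $F$ vanishes at $0$. We require the following.
\begin{enumerate}
\item The central complex $(\ag,\partial_0)$ is homotopy equivalent by end operators to its cohomology $H^\bullet(\ag)$, which is finite dimensional.
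\item For $a\in\ag$ we have $\ad a=\delta_a+\beta_a$, where $\delta_a$ is a derivation of the algebras, $|\delta_a|_r\le C\|a\|_r$, and $\|\beta_a\|_{r'}\le C\|a\|_r/(r-r')$.
\item The difference $\partial-\partial_0$ is the sum of a derivation of the algebras and an end operator, both holomorphic on $T$ and zero at $0$.
\end{enumerate}
A \emph{solution} over a local $\Oc_T$-algebra is an element $y$ of degree one, zero at the closed point, with $F+\partial y+\frac12[y,y]=0$.

\begin{prop}\label{versal}
For every deformation problem there are a germ $Z\subset T\times H^1(\ag)$, defined by $\dim H^2(\ag)$ equations, and a convergent solution over $Z$ which is formally versal. That is, on Artinian local $\Oc_T$-algebras, the map from $Z$ to gauge classes of solutions is smooth. If $T$ is a point, the tangent space of $Z$ is $H^1(\ag)$. If $\ag$ is acyclic, $Z=T$.
\end{prop}
\begin{proof}
Choose cocycles $\xi_a$ representing a homogeneous basis of $H^\bullet(\ag)$, and graded commuting variables $s_a$ of degree $1-|\xi_a|$. Let $R$ be the algebra of convergent series in the $s_a$ over $\Oc_T$. Form the semidirect product
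\[
\Gg=\bigoplus_aR\,\frac{\partial}{\partial s_a}\ \oplus\ R\otimes\ag ,
\]
and twist its differential by $y_0=\sum s_a\xi_a$. The new curvature $F+\partial y_0+\frac12[y_0,y_0]$ has coefficients in the ideal $J=\mathfrak m_T+(s)^2$. The new differential is the sum of
\[
(q,z)\mapsto\bigl(0,\ \partial_0z\pm q(y_0)\bigr)
\]
and the operator $\partial-\partial_0+\ad y_0$ acting on $R\otimes\ag$. The first operator is the $R$-linear extension of the differential of $\Cone(H^\bullet(\ag)\to\ag)$. By (1) it has a contraction $H$, an end operator whose coefficients do not depend on $s$ or $t$.

Fix a small $r$. Give the variables $x$ the radius $\tau r$, the variables $s$ the radius $\tau\epsilon$, and use $\Oc_{T,\epsilon'}$. Differentiation of coefficients by a vector field $q$ commutes with $H$. The derivations $\delta_a$ are controlled by Lemma \ref{commutator}. All other terms of an adjoint operator are bounded, by (2) and the Cauchy estimate in $s$. So we can take $M=O(1)$ and $L=O(1/\epsilon)$. Once $\epsilon'$ is small enough in terms of $\epsilon$, the curvature is $O(\epsilon^2)$, and the commutator of the differential with $H$ is $1+O(\epsilon)$. Lemma \ref{newton} applies for small $\epsilon$. By \eqref{error}, all the corrections have coefficients in $J$. We obtain $q=\sum q_a\partial/\partial s_a$ and $y$ such that
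\begin{equation}\label{master}
q\equiv0,\quad y\equiv y_0\pmod J,\qquad q(y)+F+\partial y+\tfrac12[y,y]=0 .
\end{equation}
Set the variables of nonzero degree equal to zero. For reasons of degree, the only surviving $q_a$ are those with $|\xi_a|=2$. They define $Z$, and $y$ is a solution over $Z$.

To prove versality, take a small extension $R_1\to R_1/I$, a solution $y_1$ over $R_1$, and a point of $Z(R_1/I)$ inducing its reduction up to gauge. Lifting the gauge transformation, we may assume that it induces the reduction exactly. Lift its coordinates to $s\in H^1(\ag)\otimes R_1$. Then $v=y(s)-y_1$ lies in $I\otimes\ag$, and \eqref{master} gives $\partial_0v=-\sum q_a(s)\xi_a$. Hence all $q_a(s)$ vanish and $v$ is closed. We remove its cohomology class by changing $s$ by an element of $H^1(\ag)\otimes I$, and its exact part by a gauge transformation.
\end{proof}

\begin{thm}\label{kuranishi}
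Let $\Cc\ne0$ be a smooth and proper DG category over $\C$, triangulated and idempotent complete. There is a convergent curved DGA over a germ $S\subset HH^2(\Cc)$, with smooth central fiber and $\Pc_0(r)\simeq\Cc$, whose completion at $0$ is miniversal for the Hochschild DG Lie algebra of $\Cc$.
\end{thm}
\begin{proof}
Write $\Cc\simeq\Perf B$, and apply Proposition \ref{model} to $B^{\op}$. Proposition \ref{algebraic} identifies $\Pc_0(r)$. The Lie algebra $\g$ is a deformation problem over a point. Indeed (1) is Proposition \ref{parametrix}, and (2) follows from $[a,b]=\delta_a(b)\mp\delta_b(a)$ and \eqref{cauchy}. Since end operators extend to formal series, $\g$ is quasi-isomorphic to its formal version, and so the two have the same deformation functor. Now apply Proposition \ref{versal}.
\end{proof}

We call this the \emph{Kuranishi family} of $\Cc$.

\subsection{The duality}

By Proposition \ref{gaga}, an equivalence between the categories of two smooth convergent algebras is given by a convergent finite bimodule. We call such a bimodule invertible. Our main theorem extends it to the deformations.

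\begin{thm}\label{duality}
Let $\Lambda$ over $T$ and $\Lambda'$ over $S$ be convergent curved DGAs with smooth central fibers. Let $\Uc_0$ be an invertible bimodule over the central fibers.
\begin{enumerate}
\item If $\Lambda'$ is formally versal, there are a holomorphic map $g:T\to S$ and a finite $\Lambda$-$g^*\Lambda'$-bimodule $\Uc$ over $T$ extending $\Uc_0$. If both families are Kuranishi families, $g$ is an isomorphism, and its derivative is the map on $HH^2$ induced by $\Uc_0$.
\item For any such pair $(g,\Uc)$, whether or not $\Lambda'$ is versal, and any small $r,r'$, there is a neighborhood of $0$ on which $\Uc_{t*}$ gives equivalences
\[
q\Pc_t(r)\simeq q\Pc'_{g(t)}(r'),\qquad \Pc_t(r)\simeq\Pc'_{g(t)}(r').
\]
\end{enumerate}
\end{thm}
\begin{proof}
(1) Deformations of the two algebras together with the bimodule are controlled by the DG Lie algebra
\[
\mathfrak b=\g\oplus\g'\oplus\End(\Uc_0),
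\]
the Hochschild complex of the triangular algebra defined by $\Uc_0$. Since $\Uc_0$ is invertible, the projections of $\mathfrak b$ to $\g$ and $\g'$ are surjective quasi-isomorphisms. For the formal complexes this is Keller's theorem \cite{Ke}. It passes to the convergent ones, because each of the three pieces is quasi-isomorphic to its formal version.

So the Maurer--Cartan element of $\g$ defined by $\Lambda$ lifts to $\mathfrak b$, compatibly over the Artinian quotients of $\Oc_T$. By versality we may arrange, after a gauge transformation, that its component in $\g'$ is induced from $\Lambda'$ by a formal map $\hat g:T\to S$.

Next consider $\End(\Uc_0)$ over $T\times S$. The matrix of $\mathbb U_0$ defines a connection for the deformed differentials. Let $\partial$ be the commutator with this connection, and let $F$ be the difference between its square and the required curvature. This is a deformation problem, by Proposition \ref{parametrix}, and here $\delta_a=0$. Its solutions are the extensions of $\Uc_0$. Let $Z\to T\times S$ be the germ given by Proposition \ref{versal}. The preceding paragraph gives a formal section of $Z\to T$. By Artin's theorem \cite{Ar}, a formal solution of a system of analytic equations can be approximated to any order by convergent ones. So there is a holomorphic section through the origin, and it gives $g$ and $\Uc$.

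Suppose both families are Kuranishi families. To first order, $(g,\Uc)$ gives classes in $H^1(\mathfrak b)$, so the derivative of $g$ is the isomorphism $H^1(\g)\cong H^1(\mathfrak b)\cong H^1(\g')$. Exchanging the two families gives $g':S\to T$. The composites $gg'$ and $g'g$ are bijective on tangent spaces. They therefore induce surjective endomorphisms of Noetherian local rings, and these are automorphisms.

(2) Replace $\Lambda'$ by $g^*\Lambda'$. By Propositions \ref{gaga} and \ref{parametrix}, there are a finite bimodule $\Wc_0$ and a closed map
\[
u_0:\Dc_0\to\Uc_0\otimes_{\Lambda'}\Wc_0
\]
whose cone is contracted by an end operator which is a bimodule map. We deform the pair $(\Wc_0,u_0)$, keeping the families $\Dc$ and $\Uc$ as given. The relevant Lie algebra is
\[
\ag=\End(\Wc_0)\oplus\Hom(\Dc_0,\Uc_0\otimes_{\Lambda'}\Wc_0)[-1],
\]
a subalgebra of the endomorphisms of the cone. Give the cone the connection made from $\mathbb D$, $\mathbb U$ and the matrices of $\mathbb W_0$ and $u_0$. The commutator with it preserves $\ag$, and the error in its curvature lies in $\ag$. By Proposition \ref{parametrix} this is a deformation problem over $T$.

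The central complex is, up to shift, the cone of $w\mapsto(1\otimes w)u_0$. It is acyclic because $\Uc_0$ is invertible. Proposition \ref{versal} now gives a finite bimodule $\Wc$ and a closed map $u:\Dc\to\Uc\otimes_{\Lambda'}\Wc$ over $T$. By Lemma \ref{stable}, the cone of $u_t$ is a contractible bimodule for small $t$, with the algebras completed to $\Lambda(r)$ and $\Lambda'(r')$. A contraction of a bimodule can be tensored with any module. So for \emph{every} $E$ in $q\Pc_t(r)$ we have natural homotopy equivalences
\begin{equation}\label{inverse}
E\longleftarrow E\otimes_{\Lambda(r)}\Dc_t\longrightarrow\Wc_{t*}\Uc_{t*}E .
\end{equation}

The same argument gives $\Wc'$ and an equivalence $\Dc'_t\to\Wc'_t\otimes_\Lambda\Uc_t$. Thus $\Uc_{t*}$ has a left and a right inverse, and is an equivalence of quasi-perfect categories. By Proposition \ref{finite}, it and its inverses preserve the perfect categories.
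\end{proof}

\begin{cor}\label{properties}
The Kuranishi family of $\Cc$ has the following properties.
\begin{enumerate}
\item For small $r'<r$, the restriction $\Pc_s(r)\to\Pc_s(r')$ is an equivalence for $s$ near $0$. We therefore write $\Pc_s$.
\item For $s$ near $0$, all complexes of morphisms in $\Pc_s$ have finite dimensional total cohomology.
\item Let $B$ be a smooth and proper DG algebra over the holomorphic functions on a neighborhood of $0\in T$, with $\Perf B_0\simeq\Cc$. There is a holomorphic map $g:T\to S$ with $\Perf B_t\simeq\Pc_{g(t)}$ for small $t$.
\item Every $E\in\Cc$ has a convergent, formally versal deformation over a germ in $S\times\Ext^1(E,E)$ defined by $\dim\Ext^2(E,E)$ equations. In such families the dimensions of $\Ext$ groups are upper semicontinuous at the origin, and Euler characteristics are constant.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), apply Theorem \ref{duality}(2) to $\Dc$, and use Lemma \ref{unit}.

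For (2), take two finite modules, and consider the complex of all matrices over $\Lambda(r)$ between them. By \eqref{inverse}, its identity is continuously homotopic to an operator $k$ which factors through restriction to $\Lambda(r')$. That restriction is compact, because there are finitely many words of each length. So $1-k$ has finite dimensional cokernel on the cycles, and it takes cycles to boundaries.

For (3), let $A$ be a convergent model of $B^{\op}$ over $\Oc_T$, as in Proposition \ref{model}. A smooth and proper algebra is homotopically finitely presented \cite{TV}, so the quasi-isomorphism $B^{\op}\to A$ is defined on a neighborhood of $0$. Its cone is a perfect complex, and vanishes on a smaller neighborhood. Combine Proposition \ref{algebraic} with Theorem \ref{duality}.

For (4), represent $E$ by a finite module, and apply Proposition \ref{versal} to $\End(E)$ over $S$. The last sentence follows from Proposition \ref{parametrix} and Lemma \ref{stable}.
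\end{proof}

\section{Projective manifolds}

Let $X$ be a connected projective manifold, and let $S$ be the base of the Kuranishi family of $D^b(X)$.

\subsection{Poisson structures}

The Hochschild DG Lie algebra of $D^b(X)$ is quasi-isomorphic to the Dolbeault algebra of polyvector fields $\A^{0,\bullet}(X;\wedge^\bullet T_X)[1]$ with the Schouten bracket. This is Kontsevich's formality theorem \cite{K1} in its global form \cite{Y,V}, combined with \cite{LV,Ke}. Fix such a quasi-isomorphism. A holomorphic Poisson structure $\Pi$ gives the Maurer--Cartan element $\hbar\Pi$, and so a formal deformation of $D^b(X)$, its formal quantization.

\begin{cor}\label{poisson}
For every holomorphic Poisson structure $\Pi$ on $X$ and every $N$, there is a convergent curved DGA over a disc which agrees with the formal quantization of $\Pi$ modulo $\hbar^N$. Its categories $\Pc_\hbar$ are proper, $\Pc_0\simeq D^b(X)$, and every equivalence $D^b(X)\simeq D^b(Y)$ with $Y$ projective extends to it.

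If the canonical bundle of $X$ is trivial, $S$ is a neighborhood of $0$ in $HH^2(X)$.
\end{cor}
\begin{proof}
The formal quantization is induced by a formal arc in $S$. Approximate it by a convergent arc \cite{Ar}, and apply Theorem \ref{duality} and Corollary \ref{properties}. If the canonical bundle is trivial, the Lie algebra of polyvector fields is unobstructed \cite{BK}, so $S$ is smooth.
\end{proof}

For a projective K3 surface this gives a family of proper categories over a ball of dimension $22$.

\subsection{Complex structures and gerbes}

Let $\varphi_t\in\A^{0,1}(X;T_X)$ and $B_t\in\A^{0,2}(X)$ depend holomorphically on $t\in T$ and vanish at $0$. Suppose that $\dbar_t=\dbar+\varphi_t\cdot\partial$ has square zero and that $\dbar_tB_t=0$. Then
\[
\A_t=(\A^{0,\bullet}(X),\dbar_t,B_t)
\]
is the curved Dolbeault algebra of a complex manifold $X_t$ with a gerbe. Its perfect category $\Pc_{\A_t}$, in the sense of \cite{B1,B2}, is an enhancement of the derived category of twisted sheaves on $X_t$ with bounded coherent cohomology \cite{B1,BD,AB}.

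\begin{thm}\label{dolbeault}
There is a holomorphic map $g:T\to S$ such that $\Pc_{\A_t}\simeq\Pc_{g(t)}$ for all small $t$.
\end{thm}
\begin{proof}
By Theorem \ref{duality}, it suffices to find a convergent curved DGA over $T$, with smooth central fiber, such that $\Pc_t(r)\simeq\Pc_{\A_t}$.

\emph{The kernel.} Let $G$ be a vector bundle which generates $D^b(X)$, and put $\B=\A^{0,\bullet}(X;\End G)$. A Chern connection on $G$ gives $\dbar_t$-connections $\nabla_t=\dbar+\varphi_t\cdot\nabla^{1,0}$. They make $\B$ a curved DGA with curvature $\kappa_t=\nabla_t^2+B_t$. Let $k$ be the Hodge homotopy on $\B$ at $t=0$, and let $1,\xi_1,\dots,\xi_n$ be a basis of the harmonic forms. Homotopy transfer for curved algebras \cite{FOOO} is given, formally in $t$ and $x$, by the equation
\[
\bigl(1+k(\nabla_t-\nabla_0)\bigr)\theta=\sum x_i\xi_i-k(\kappa_t+\theta^2)
\]
for $\theta\in\Lambda^{\op}\otimes\B$. Up to sign, $c_t$ and the $d_tx_i$ are the harmonic components of $\kappa_t+(\nabla_t-\nabla_0)\theta+\theta^2$.

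For small $t$ the operator on the left is elliptic of order zero and invertible on $L^2$, hence on every Sobolev space $H^m$. The contraction principle solves the equation in $\Oc_{T,\epsilon}\otimes\Lambda^{\op}_\rho\otimes H^m$, for one $m>\dim X$ and small $\epsilon,\rho$. Since $k$ gains a derivative, the solution lies in these spaces for all $m$. We obtain a convergent curved DGA with smooth central fiber, and a $\Lambda$-$\A_t$-bimodule
\[
\Gc_t=\bigl(\Lambda\otimes\A^{0,\bullet}(X;G),\ d_t+\nabla_t+\theta\bigr).
\]
Let $\Gc_t^\vee$ be its dual. Fix $r<\rho$, and set
\[
\Phi E=E\otimes_{\Lambda(r)}\Gc_t,\qquad \Psi F=F\otimes_{\A_t}\Gc_t^\vee .
\]

The fiber $\Gc_{t,y}$ at $y\in X$ is a finite left module. For $\rho$ small, the proof of Proposition \ref{algebraic} shows that every $\Gc_{0,y}$ is a retract of a cellular module over $\Lambda(\rho)$. So the end operators of Propositions \ref{parametrix} and \ref{finite} for these modules converge beyond the radius $r$. Since $G$ generates, the complexes of morphisms between the $\Gc_{0,y}$ compute the $\Ext$ groups between skyscraper sheaves.

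\emph{$\Phi$ is fully faithful.} The linearization of $\theta$ is a closed map
\[
\Dc_t^\vee\to\Gc_t\otimes_{\A_t}\Gc_t^\vee=\Lambda\otimes\B\otimes\Lambda .
\]
At $t=0$, $x=0$ it is the inclusion of the harmonic forms, whose cone has a Hodge contraction $k_0$. The commutator of $k_0$ with the connection of the cone is the sum of the invertible operator $1+[\nabla_t-\nabla_0,k_0]$ and a series of operators which gain a derivative. That series is small on $H^m$ when $\rho$ and $t$ are small. So the commutator is invertible on $H^m$, and by the gain of a derivative also on smooth forms. Thus the cone is a contractible bimodule. Taking coefficients in $\Hom_\C(E,E')$, we find that
\[
\Hom(E\otimes_{\Lambda(r)}\Dc_t,E')\to\Hom_\C(E,E'\otimes\B)=\Hom(\Phi E,\Phi E')
\]
is a homotopy equivalence. Now use Lemma \ref{unit}.

\emph{Both functors preserve perfect objects.} Let $E$ be finite. The part of $\Phi E$ of form degree zero is the smooth family of complexes $E\otimes_{\Lambda(r)}\Gc_{t,y}$. Take the operators $H$ from the proof of Proposition \ref{finite} at finitely many points $y$, and patch them by a fine enough partition of unity. The commutator of the result with the differential is $1$, plus a small term independent of $E$, plus a map of finite rank over $C^\infty(X)$. By the proof of Lemma \ref{quillen}, the family is homotopy equivalent to a bounded complex of vector bundles. As in \cite{B1}, the connection transfers to that complex, because the filtration by form degree is finite. The same argument, with a second parameter in $X$, shows that
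\[
\Jc_t=\Gc_t^\vee\otimes_{\Lambda(r)}\Gc_t
\]
is equivalent to a perfect twisted complex on $X_t\times X_t$.

For $F$ in $\Pc_{\A_t}$, the connection of $\Psi F$ is an elliptic first order differential plus a series of operators of order zero. A pseudodifferential parametrix has commutator $1-P$ with it, where $P$ is a convergent series of operators of order $-1$. These are compact on $H^m$. So $P$ is a finite sum of smoothing operators of finite rank, plus a series of norm less than $1$ which gains a derivative. By Lemma \ref{quillen}, $\Psi F$ lies in $\Pc_t(r)$.

\emph{$\Phi$ is essentially surjective.} The functor $\Phi\Psi$ has kernel $\Jc_t$, whose fiber at $(y,z)$ is $\Hom(\Gc_{t,y},\Gc_{t,z})$. Apply Lemma \ref{stable} to these fibers, and use the compactness of $X$. For small $t$, the support of $\Jc_t$ lies in a small neighborhood of the diagonal. Also, $\End(\Gc_{t,y})$ has no cohomology in negative degrees, and has $H^0=\C$. (The identity is nonzero in $H^0$, since its Riesz projection is close to a nonzero element of a complex with no negative terms.)

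The restriction of $\Jc_t$ to $\{y\}\times X_t$ is $\Phi(\Gc_{t,y}^\vee)$. Its support is a compact analytic subset of a coordinate ball, hence finite. Since $\Phi$ is fully faithful, it is simple and has no negative self-extensions. It is therefore a shifted skyscraper sheaf \cite[Lemma 4.5]{H}. As in \cite[Corollary 5.23]{H}, $\Jc_t$ is then a shift of a twisted line bundle on the graph of a holomorphic map $X_t\to X_t$. This map is close to the identity, so it is finite of degree one, and hence biholomorphic. Thus $\Phi\Psi$ is an equivalence, and $\Phi:\Pc_t(r)\to\Pc_{\A_t}$ is essentially surjective.
\end{proof}

\begin{rem}
Let $X$ be an abelian variety, and let $B$ be a small constant form of type $(0,2)$. By \cite{B2,AB}, the perfect category of the gerbe defined by $B$ is that of a noncommutative dual torus. Theorems \ref{dolbeault} and \ref{duality}, the latter applied to the Poincar\'e bundle, show that these categories are fibers of the Kuranishi family of $X^\vee$.
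\end{rem}

\end{document}
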